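\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OPT}{\mathrm{OPT}}
\renewcommand{\epsilon}{\varepsilon}

\title{Reaching $2$ for capacitated vehicle routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $2$-approximation algorithm for capacitated vehicle routing in general metrics, with unit or splittable demands. For unsplittable demands we obtain the ratio $2+\ln 2+\epsilon$, for any fixed $\epsilon>0$. These are the guarantees that tour partitioning was known to have when it is given an \emph{optimum} traveling salesman tour.

Partitioning a tour adds at most the radial lower bound $\Delta$ to its cost. We show how to compute a tour of cost at most $2\,\OPT-\Delta$. Like Traub and Vygen for the $s$-$t$-path TSP, we guess cuts that a spanning tree should cross only once, and we charge every guess for both its tree and its parity correction. Our cuts do not form a chain, so their dynamic program does not apply. Instead, we find a cheapest guess by weighted linear matroid parity.
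\end{abstract}

\section{Introduction}

Capacitated vehicle routing goes back to Dantzig and Ramser \cite{DR59} and is one of the most studied generalizations of the traveling salesman problem. Since the 1980s, its approximation algorithms have followed one scheme: compute a tour through all clients and cut it into pieces that fit into a vehicle. For unit demands this yields the ratio $2$ if the tour is optimum, but only $\frac52$ if it comes from the algorithm of Christofides \cite{Chr76} and Serdyukov \cite{Ser78}. To our knowledge, only a tiny part of this difference has been recovered in polynomial time. In this paper we recover all of it.

An instance consists of a set $V$ of $n\ge1$ clients, a depot $r\notin V$, a metric $c$ on $V\cup\{r\}$, and rational demands $d(v)>0$ for $v\in V$. Distinct points may have distance zero. A \emph{route} is a closed walk that starts and ends in $r$ and visits at least one client. A solution is a list of routes, each delivering a total amount of at most $1$ to the clients it visits, such that every client receives its demand. We minimize the total length of the routes and denote the optimum by $\OPT$. There are three standard variants:
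\begin{itemize}
\item With \emph{splittable} demands, several routes may serve the same client. Identical routes are output once, with their multiplicity.
\item With \emph{unsplittable} demands, $d(v)\le1$ for all $v$, and every client must be served by a single route.
\item The \emph{unit-demand} variant is the unsplittable one with $d(v)=1/Q$ for all $v$, where the positive integer $Q$ is part of the input.
\end{itemize}

We use the following notation. The \emph{depth} of $v\in V\cup\{r\}$ is $\rho(v):=c(r,v)$, and $\rho(U):=\sum_{v\in U}\rho(v)$ for $U\subseteq V$. The set $\delta(U)$ consists of the edges with exactly one endpoint in $U$. For a walk or a multiset of edges $H$, we write $c(H)$ for its total length. For a route $H$, let $p(H)$ be the largest depth of a vertex on $H$. A \emph{tour} is a route that visits every client exactly once. Finally,
\[
\Delta:=2\sum_{v\in V}d(v)\rho(v).
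\]

The classical analysis is due to Haimovich and Rinnooy Kan \cite{HR85} and Altinkemer and Gavish \cite{AG90}. It rests on two facts, whose short proofs we include. The first says that $\Delta$ is a lower bound. We will need the middle term of this inequality.

\begin{proposition}\label{prop:radial}
In each variant, if $H_1,\dots,H_m$ are the routes of a solution, then
\[
\Delta\ \le\ \sum_{i=1}^m 2p(H_i)\ \le\ \sum_{i=1}^m c(H_i).
\]
\end{proposition}
\begin{proof}
Let $H_i$ deliver the amount $d_i(v)$ to $v$. Since $\sum_v d_i(v)\le1$, we have $\sum_v d_i(v)\rho(v)\le p(H_i)$. Summing over $i$ gives the first inequality. The second follows from the triangle inequality.
\end{proof}

The second fact says that $\Delta$ pays for cutting a tour into feasible routes.

\begin{proposition}\label{prop:partition}
Given a tour of cost $\tau$, one can compute in polynomial time a solution of cost at most
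\begin{itemize}
\item[(a)] $(1-\frac1Q)\tau+\Delta$ for unit demands;
\item[(b)] $\tau+\Delta$ for splittable demands.
\end{itemize}
\end{proposition}
\begin{proof}
Let the tour be $r=v_0,v_1,\dots,v_n,v_{n+1}=r$.

(a) If $Q\ge n$, the tour itself is a solution, and its cost satisfies the bound because $\tau\le2\rho(V)=Q\Delta$. Let $Q<n$. Going from $v_j$ to $v_{j+1}$ via the depot increases the cost by $\rho(v_j)+\rho(v_{j+1})-c(v_j,v_{j+1})$. These increases, for $j=0,\dots,n$, sum to $2\rho(V)-\tau$. Making the detour for all $j$ in one residue class modulo $Q$ yields a solution. The best of the $Q$ classes adds at most $(2\rho(V)-\tau)/Q=\Delta-\tau/Q$.

(b) Represent $v_1,\dots,v_n$ by consecutive half-open intervals of lengths $d(v_1),\dots,d(v_n)$. Cut the line at the points of $\theta+\mathbb Z$, where $\theta\in[0,1)$ is uniformly random, and serve each piece by one route. A cut point in the interval of $v$ causes a trip from $v$ to the depot and back, which costs $2\rho(v)$. The expected number of such points is $d(v)$, so the expected cost is at most $\tau+\Delta$. These numbers of cut points change at no more than $n+1$ values of $\theta$. Hence we can find a best $\theta$ in polynomial time.
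\end{proof}

An optimum tour costs at most $\OPT$. Thus an $\alpha$-approximation algorithm for the TSP yields the ratio $\alpha+1$. The best published value of $\alpha$ that we know of is about $\frac32-10^{-34}$ \cite{KKO21,GKL24}.

Bompadre, Dror, and Orlin \cite{BDO06} improved on $\alpha+1$ by an amount that vanishes as $Q$ grows. The first improvement by a constant is due to Blauth, Traub, and Vygen \cite{BTV23}, whose work is the closest to ours. They showed that if $\Delta$ is very close to $\OPT$, then one can find a tour of cost not much more than $\OPT$. This gains about $\frac1{3000}$. For unsplittable demands, Friggstad, Mousavi, Rahgoshay, and Salavatipour \cite{FMRS22} obtained the ratio $\alpha+1+\ln2+\epsilon$. See Table~\ref{tab:ratios}. Better ratios are known for special metrics, for instance $1.95$ for unit demands in graphic metrics \cite{MZ23}.

\begin{table}[ht]
\centering
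\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
\textbf{reference} & \textbf{unit or splittable} & \textbf{unsplittable}\\
\hline
Haimovich and Rinnooy Kan \cite{HR85}, & & \\
Altinkemer and Gavish \cite{AG87,AG90} & $2.5$ & $3.5$\\
\hline
Blauth, Traub, and Vygen \cite{BTV23} & $2.4997$ & $3.4994$\\
\hline
Friggstad et al.\ \cite{FMRS22} & -- & $3.194$\\
\hline
this paper & $2$ & $2.694$\\
\hline
\end{tabular}
\caption{Approximation ratios for general metrics and arbitrary capacity, rounded up.\label{tab:ratios}}
\end{table}

We share the goal of \cite{BTV23}, namely a tour that gets cheaper as $\Delta$ grows, but reach it differently. We compute a tour of cost at most
\begin{equation}\label{eq:goal}
2\,\OPT-\Delta .
\end{equation}
The term $-\Delta$ cancels the cost of partitioning.

Our approach has a resemblance to the algorithm of Traub and Vygen \cite{TV19} for the $s$-$t$-path TSP. It guesses \emph{lonely} cuts and edges, where an optimum solution crosses only once. The guess splits the instance into smaller path instances, and the spanning tree is required to cross each guessed cut once, so that these cuts need no parity correction. All guesses are then compared by an objective that includes both the tree and its parity correction. Our algorithm has a similar objective, but neither their linear programs nor their recursion.

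Two of our ingredients have been used before. Turning a tree into a path by doubling only the edges off one tree path is a standard device; see, e.g., \cite{BCKLMM07}. For \emph{given} depots and terminals, forests with one depot and one terminal in each component can be found by matroid intersection, as in the work of Bae and Rathinam \cite{BR12} on multiple Hamiltonian paths. In our setting the terminals are unknown and have to be chosen in pairs, which leads to matroid parity.

\section{Outline of the algorithm}

We first explain where the saving in \eqref{eq:goal} comes from.

Fix an optimum solution and cut each of its routes at a deepest vertex. This gives two \emph{halves}, each leading away from the depot. For this overview, assume that every client lies on exactly one half and that no half is empty. A half with client set $U$ is a path from $r$ to its last client $b_U$. The two halves of a route are joined by an edge between their last clients, which we call a \emph{link}. Without the links, the optimum solution is a spanning tree with exactly one edge in each of the cuts $\delta(U)$. We call these cuts \emph{lonely}.

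Suppose we knew the lonely cuts and the links. Then we could compute a cheapest spanning tree $S$ with $|S\cap\delta(U)|=1$ for every lonely cut. Doubling $S$ would give a tour, but much of this doubling is unnecessary. Consider the paths in $S$ from $r$ to the vertices $b_U$. They are edge-disjoint because the cuts are lonely. Together with the links they form cycles through $r$, so their edges need no parity correction. We therefore save at least $\rho(b_U)$ for every half, and we pay for the links only once. The total saving is at least $2p(H)$ per route $H$, and hence at least $\Delta$ by Proposition~\ref{prop:radial}.

The condition on the lonely cuts is essential. In an arbitrary spanning tree, the paths to many deep clients can share a long trunk, and then the savings do not add up.

We know neither the cuts nor the links. In \cite{TV19} the guessed cuts form a chain, and the best guess is a shortest path in an auxiliary digraph. Here the sets $U$ are disjoint, and there can be linearly many of them. However, the sets $U$ need not be guessed separately. They are the components of $S-r$, and all we require is that each component contains
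\begin{itemize}
\item exactly one client that is attached to the depot, and
\item exactly one client that is incident to a link.
\end{itemize}
Each requirement says that certain vectors form a basis. An edge between two clients in $S$ contributes one vector to each of the two bases, and a link between two clients contributes two vectors to the second basis. So we are choosing \emph{pairs} of vectors, which is the linear matroid parity problem. Our bound on the cost of the tour is a linear function of the chosen pairs, and we can minimize it exactly.

A guess need not respect the capacity. It only serves to produce a cheap tour, and the capacity is enforced afterwards by partitioning that tour.

\section{Optimizing over all guesses}\label{sec:algorithm}

We now describe the algorithm in full. To deal with empty halves, we also allow links between a client and the depot.

A \emph{guess} is a triple $(F,A,L)$ consisting of
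\begin{itemize}
\item the edge set $F$ of a forest with vertex set $V$;
\item a set $A\subseteq V$; and
\item a set $L$ of edges on $V\cup\{r\}$, the links, such that every client is incident to at most one link.
\end{itemize}
Let $B$ denote the set of clients that are incident to a link. We require that every component of $(V,F)$ contains exactly one vertex of $A$ and exactly one vertex of $B$. These two vertices may coincide. Then
\[
S:=F\cup\{\{r,a\}:a\in A\}
\]
is a spanning tree on $V\cup\{r\}$, and $|S\cap\delta(U)|=1$ for the vertex set $U$ of every component of $(V,F)$. The \emph{price} of the guess is
\begin{equation}\label{eq:price}
w(F,A,L)\ :=\ 2c(S)-\rho(B)+c(L)\ =\ 2c(F)+2\rho(A)-\rho(B)+c(L).
\end{equation}
Here $c(S)$ pays for the tree, $c(L)$ pays for the links, and $c(S)-\rho(B)$ will pay for parity correction.

To minimize the price, we use the following result.

\begin{theorem}[Iwata and Kobayashi \cite{IK22}]\label{thm:parity}
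Let a finite collection of pairs of vectors in $\mathrm{GF}(2)^N$ be given, with a rational weight for each pair. Call a subcollection a \emph{parity base} if its vectors, counted with multiplicity, form a basis of $\mathrm{GF}(2)^N$. There is a deterministic polynomial-time algorithm that finds a parity base of minimum total weight or decides that none exists.
\end{theorem}

Negative weights cause no difficulty, because every parity base consists of $N/2$ pairs.

Let $X$ and $Y$ be vector spaces over $\mathrm{GF}(2)$ with bases $(x_v)_{v\in V}$ and $(y_v)_{v\in V}$, respectively. In the space $X\oplus Y$ of dimension $2n$ we consider the $O(n^2)$ pairs listed in Table~\ref{tab:pairs}. A parity base exists, since we can take the pairs $(x_v,y_v)$ for all $v\in V$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|l|l|}
\hline
\textbf{type} & \textbf{one pair for all} & \textbf{vectors} & \textbf{weight} & \textbf{meaning}\\
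\hline
1 & $\{u,v\}\in\binom V2$ & $x_u+x_v,\ \ y_u+y_v$ & $2c(u,v)$ & $\{u,v\}\in F$\\
2 & $\{a,a'\}\in\binom V2$ & $x_a,\ \ x_{a'}$ & $2\rho(a)+2\rho(a')$ & $a,a'\in A$\\
3 & $\{b,b'\}\in\binom V2$ & $y_b,\ \ y_{b'}$ & $c(b,b')-\rho(b)-\rho(b')$ & $\{b,b'\}\in L$\\
4 & $(a,b)\in V\times V$ & $x_a,\ \ y_b$ & $2\rho(a)$ & $a\in A$, $\{b,r\}\in L$\\
\hline
\end{tabular}
\caption{The matroid parity instance.\label{tab:pairs}}
\end{table}

The algorithm has three steps.
\begin{enumerate}
\item Compute a parity base of minimum weight, and read off $(F,A,L)$ from the last column of Table~\ref{tab:pairs}.
\item For every component of $(V,F)$, let $P_U$ be the path in $S$ from $r$ to the vertex of $B$ in that component, where $U$ is its vertex set. Let $Z$ be the multiset consisting of one copy of each edge on these paths, two copies of every other edge of $S$, and one additional copy of every link.
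\item Traverse $Z$ along an Eulerian walk starting in $r$, and shortcut it to a tour.
\end{enumerate}
Note that the demands play no role in these steps.

\section{Properties of the algorithm}

We prove three properties: the first step finds a guess of minimum price, the price bounds the cost of the tour, and some guess has a small price. We begin with the correspondence between parity bases and guesses.

\begin{lemma}\label{lem:cheapest}
Step 1 computes a guess of minimum price in polynomial time.
\end{lemma}
\begin{proof}
Let $F$ be a set of edges on $V$, and let $a_1,\dots,a_k$ be a list of clients. Consider the multigraph on $V\cup\{r\}$ with the edges of $F$ and the edges $\{r,a_1\},\dots,\{r,a_k\}$. The vectors $x_u+x_v$ for $\{u,v\}\in F$ and the vectors $x_{a_1},\dots,x_{a_k}$ are the columns of its incidence matrix, with the row of $r$ deleted. They form a basis of $X$ if and only if this multigraph is a spanning tree. Equivalently,
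\begin{equation}\label{eq:basis}
\text{$(V,F)$ is a forest, and each of its components contains $a_i$ for exactly one index $i$.}
\end{equation}
The same statement holds for $Y$. Every vector in Table~\ref{tab:pairs} lies in $X$ or in $Y$. Hence a collection of pairs is a parity base if and only if its vectors in $X$ form a basis of $X$ and its vectors in $Y$ form a basis of $Y$.

Consider a parity base, and let $(F,A,L)$ be read off from it. By \eqref{eq:basis} for $X$, the graph $(V,F)$ is a forest, no client is put into $A$ twice, and every component contains exactly one vertex of $A$. By \eqref{eq:basis} for $Y$, no client is incident to two links, and every component contains exactly one vertex of $B$. So $(F,A,L)$ is a guess.

The pairs of type 1 have total weight $2c(F)$, and those of types 2 and 4 have total weight $2\rho(A)$. The pairs of type 3 have total weight $c(L)-\rho(B)$, because a link $\{b,r\}$ contributes $c(b,r)-\rho(b)=0$ to this expression. Thus the weight of the parity base equals the price \eqref{eq:price}.

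Conversely, consider a guess $(F,A,L)$ with $k_1$ links to the depot and $k_2$ links between clients. Then $|A|=|B|=k_1+2k_2$. Represent the edges of $F$ by pairs of type 1 and the links between clients by pairs of type 3. Combine the $k_1$ links to the depot with $k_1$ distinct vertices of $A$ into pairs of type 4. Group the remaining $2k_2$ vertices of $A$ arbitrarily into pairs of type 2. By \eqref{eq:basis}, this is a parity base, and it represents $(F,A,L)$.

The lemma now follows from Theorem~\ref{thm:parity}.
\end{proof}

Next we verify that the price pays for the tour. This is where we use that the tree crosses each guessed cut only once.

\begin{lemma}\label{lem:tour}
For any guess $(F,A,L)$, Steps 2 and 3 produce a tour of cost at most $w(F,A,L)$.
\end{lemma}
\begin{proof}
Let $U$ be the vertex set of a component of $(V,F)$, and let $b_U$ be its vertex in $B$. The path $P_U$ starts with the unique edge of $S\cap\delta(U)$ and then stays inside $U$. Hence the paths $P_U$ are pairwise edge-disjoint.

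A client has odd degree in the union of these paths if and only if it belongs to $B$. The same is true for its degree in $L$. All other edges are taken twice, so every client has even degree in $Z$. As the sum of all degrees is even, $r$ has even degree too. Moreover, $Z$ contains the spanning tree $S$. Therefore the Eulerian walk in Step 3 exists and visits every client.

By the triangle inequality, $c(P_U)\ge\rho(b_U)$. Consequently,
\[
c(Z)\ =\ 2c(S)-\sum_U c(P_U)+c(L)\ \le\ 2c(S)-\rho(B)+c(L)\ =\ w(F,A,L).
\]
Shortcutting does not increase the cost.
\end{proof}

It remains to exhibit a guess of small price. We allow the routes in the next lemma to share clients, so that it also applies to splittable demands.

\begin{lemma}\label{lem:exists}
Let $H_1,\dots,H_m$ be routes that together visit all clients. Then there is a guess of price at most
\[
\sum_{i=1}^m\bigl(2c(H_i)-2p(H_i)\bigr).
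\]
\end{lemma}
\begin{proof}
Cut each route $H_i$ at one visit of a vertex $z_i$ of depth $p(H_i)$. After reversing the second part, we obtain two walks from $r$ to $z_i$, the halves of $H_i$. Their lengths sum to $c(H_i)$. Assign every client to exactly one of the $2m$ halves, among those that visit it.

Consider a half of $H_i$, and let $\ell$ be its length. Let $v_1,\dots,v_h$ be the clients assigned to it, in the order of their first visits. If $h\ge1$, put $v_1$ into $A$, put the edges $\{v_j,v_{j+1}\}$ for $1\le j<h$ into $F$, and set
\[
b:=v_h,\qquad \lambda:=\rho(v_1)+\sum_{j=1}^{h-1}c(v_j,v_{j+1}).
\]
If $h=0$, set $b:=r$ and $\lambda:=0$. In both cases, the triangle inequality gives
\[
\lambda+c(b,z_i)\le\ell \qquad\text{and}\qquad \rho(b)+c(b,z_i)\ge\rho(z_i).
\]
Subtracting the second inequality from twice the first, we get
\begin{equation}\label{eq:half}
2\lambda-\rho(b)+c(b,z_i)\ \le\ 2\ell-\rho(z_i).
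\end{equation}

Let $b',\lambda',\ell'$ be the corresponding data of the other half of $H_i$. No client is assigned to both halves, so $b=b'$ is only possible if both equal $r$. Unless this is the case, put the link $\{b,b'\}$ into $L$.

We do this for all routes. Then the components of $(V,F)$ are the paths $v_1,\dots,v_h$ of the halves with $h\ge1$. Such a path contains exactly one vertex of $A$, namely $v_1$. Its only vertex incident to a link is $v_h$, which is incident to exactly one link. So $(F,A,L)$ is a guess.

The contribution of $H_i$ to the price \eqref{eq:price} is
\[
2\lambda+2\lambda'-\rho(b)-\rho(b')+c(b,b').
\]
This also holds if $b=b'=r$, when the contribution is zero. Using $c(b,b')\le c(b,z_i)+c(b',z_i)$ and applying \eqref{eq:half} to both halves, we bound it by
\[
2\ell+2\ell'-2\rho(z_i)\ =\ 2c(H_i)-2p(H_i).
\]
Summing over $i$ completes the proof.
\end{proof}

\section{The approximation ratio $2$}

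We now combine the three lemmas and obtain the bound \eqref{eq:goal}.

\begin{theorem}\label{thm:tour}
In each of the three variants, the algorithm of Section~\ref{sec:algorithm} computes in polynomial time a tour of cost at most $2\,\OPT-\Delta$.
\end{theorem}
\begin{proof}
Let $H_1,\dots,H_m$ be the routes of an optimum solution. They visit all clients because all demands are positive. By Lemma~\ref{lem:exists} and Proposition~\ref{prop:radial}, some guess has price at most
\[
2\,\OPT-\sum_{i=1}^m2p(H_i)\ \le\ 2\,\OPT-\Delta.
\]
By Lemma~\ref{lem:cheapest}, the guess computed in Step 1 is no more expensive. Lemma~\ref{lem:tour} gives the bound on the tour. Steps 2 and 3 clearly take polynomial time.
\end{proof}

Partitioning this tour yields our main result.

\begin{theorem}\label{thm:main}
Capacitated vehicle routing has a deterministic polynomial-time approximation algorithm with ratio $2-\frac1Q$ for unit demands, and with ratio $2$ for splittable demands.
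\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:partition} to the tour from Theorem~\ref{thm:tour}. For splittable demands, the cost is at most $(2\,\OPT-\Delta)+\Delta=2\,\OPT$. For unit demands, it is at most
\[
\Bigl(1-\frac1Q\Bigr)(2\,\OPT-\Delta)+\Delta
\ =\ \Bigl(2-\frac2Q\Bigr)\OPT+\frac{\Delta}{Q}
\ \le\ \Bigl(2-\frac1Q\Bigr)\OPT,
\]
where we used $\Delta\le\OPT$.
\end{proof}

\section{Unsplittable demands}

For unsplittable demands we insert our tour into the algorithm of Friggstad et al.\ \cite{FMRS22}. Apart from the use of Theorem~\ref{thm:tour}, the arguments in this section are theirs. We include them because we need the dependence on $\Delta$ explicitly.

Fix $0<\eta\le\frac12$. Call a client \emph{small} if $d(v)\le\eta$, and \emph{large} otherwise. In the following version of tour partitioning, large clients pay twice as much as small ones.

\begin{lemma}\label{lem:unsplit}
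Given a tour of cost $\tau$ and a set $V'\subseteq V$, one can compute in polynomial time routes that serve $V'$ without splitting any demand and have total cost at most
\[
\tau+\frac{2}{1-\eta}\sum_{v\in V'\text{ small}}d(v)\rho(v)+\frac{4}{1-\eta}\sum_{v\in V'\text{ large}}d(v)\rho(v).
\]
\end{lemma}
\begin{proof}
Shortcut the tour to $V'$. Represent the clients, in tour order, by consecutive half-open intervals whose lengths are their demands. Choose $\theta\in[0,1-\eta)$ uniformly at random. Say that a client is \emph{hit} if its interval contains a point of $\theta+(1-\eta)\mathbb Z$. Client $v$ is hit with probability at most $d(v)/(1-\eta)$.

Follow the tour. After serving a small client $v$ that is hit, go to the depot and back, at cost $2\rho(v)$. At a large client $v$ that is hit, do so both before and after serving it, at cost $4\rho(v)$. Split the resulting walk into routes at its visits of the depot. The expected cost is at most the claimed bound.

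A route that serves a large hit client serves no other client. Any other route serves a sequence of consecutive clients that are not hit, possibly followed by one small client. The intervals of that sequence lie between two consecutive points of $\theta+(1-\eta)\mathbb Z$. So the load is at most $(1-\eta)+\eta=1$.

The set of hit clients changes at no more than $n+1$ values of $\theta$. Hence we can find a best $\theta$ in polynomial time.
\end{proof}

The factor two for large clients is offset by serving half of them in advance.

\begin{theorem}
For every fixed $\epsilon>0$, capacitated vehicle routing with unsplittable demands has a deterministic polynomial-time $(2+\ln2+\epsilon)$-approximation algorithm.
\end{theorem}
\begin{proof}
We may assume that $\epsilon$ is rational and at most $1$. Let $\eta:=\epsilon/4$, and fix a rational $\gamma$ with $\ln2\le\gamma\le\ln2+\epsilon/2$.

Let $\mathcal K$ be the family of nonempty sets of large clients with total demand at most $1$. Each $K\in\mathcal K$ has fewer than $1/\eta$ elements. So we can list $\mathcal K$ in polynomial time and compute the length $t(K)$ of a shortest route through each $K$. Let $\xi$ be an optimum solution of the linear program
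\[
\min\Bigl\{\sum_{K\in\mathcal K}t(K)\,\xi_K\ :\ \sum_{K\ni v}\xi_K\ge1\text{ for every large client }v,\ \ \xi\ge0\Bigr\}.
\]
Its value is at most $\OPT$, since we can shortcut each route of an optimum solution to the large clients it serves.

Select every $K\in\mathcal K$ independently with probability $\min\{1,\gamma\xi_K\}$. A large client $v$ belongs to no selected set with probability at most
\[
\prod_{K\ni v}e^{-\gamma\xi_K}\ \le\ e^{-\gamma}\ \le\ \tfrac12 .
\]
Let $V'$ be the set of all clients that belong to no selected set, and define
\[
\Phi:=\sum_{K\text{ selected}}t(K)+\frac{2}{1-\eta}\sum_{v\in V'\text{ small}}d(v)\rho(v)+\frac{4}{1-\eta}\sum_{v\in V'\text{ large}}d(v)\rho(v).
\]
Then $\mathbb E[\Phi]\le\gamma\,\OPT+\Delta/(1-\eta)$. The conditional expectation of $\Phi$ can be computed in polynomial time after any of the choices have been fixed. Fixing them one at a time, we deterministically find a selection with $\Phi\le\mathbb E[\Phi]$.

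Use one route for each selected set, serving every client of these sets on just one of them. Serve $V'$ by applying Lemma~\ref{lem:unsplit} to the tour from Theorem~\ref{thm:tour}. The total cost is at most
\[
2\,\OPT-\Delta+\Phi
\ \le\ (2+\gamma)\,\OPT+\frac{\eta}{1-\eta}\,\Delta
\ \le\ (2+\ln2+\epsilon)\,\OPT,
\]
because $\Delta\le\OPT$ and $\eta/(1-\eta)\le2\eta=\epsilon/2$.
\end{proof}

We do not obtain a constant below $2$ for unit demands and unbounded $Q$. Such a result cannot come from a better tour and Proposition~\ref{prop:partition} alone: if $Q$ clients lie at a single point, then both $\Delta$ and the cost of an optimum tour equal $\OPT$. It would therefore require a better partitioning bound or a different scheme.

\end{document}
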